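\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem*{conj}{Conjecture}

\newcommand{\Pk}{\mathbb{P}^k}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1][Proof]{\noindent\textbf{\underline{#1:}} }

\title{\textbf{Fatou directions, Lyapunov exponents, and Green currents on $\mathbb{P}^k(\mathbb{C})$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an endomorphism of $\Pk$ of degree $d\geq2$, with Green current $T$. We describe the growth of $d_xf^n$ at typical points of the trace measures $\sigma_q=T^q\wedge\omega^{k-q}$, which are in general not invariant. Dujardin conjectured that, at $\sigma_q$-almost every point outside the support of $T^{q+1}$, the vectors with no exponential growth form a subspace of codimension exactly $q$, and that all other vectors have upper Lyapunov exponent at least $\frac12\Log d$. He proved it for $q=1$. We prove it for every $q$, and for lower exponents. We also show that the absolute continuity relations between $\sigma_0,\dots,\sigma_k$ determine which singular values of $d_xf^n$ grow like $d^{n/2}$, and we extend the expansion estimate to Green currents on compact K\"ahler manifolds. A Pesin-type formula adapts to non-invariant measures Tapiero's comparison of the equilibrium measure with products of $T^r$ and flat forms.
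\end{abstract}

\section{Introduction}

\subsection{Overview}

\subsubsection{Classical results on the equilibrium measure}

Let $f$ be a holomorphic endomorphism of $\Pk$ of algebraic degree $d\geq2$, and let $\omega$ be the Fubini-Study form of mass $1$. The smooth forms
$$\omega_n:=d^{-n}(f^n)^*\omega$$
converge to the Green current $T$. It satisfies $f^*T=d\cdot T$, and $T=\omega+dd^cg$ with $g$ continuous, see \cite{DSsurvey}. For $0\leq q\leq k$ we set
$$\sigma_q:=T^q\wedge\omega^{k-q},\qquad J_q:=\mathrm{Supp}(T^q).$$
Each $\sigma_q$ is a probability measure. The first one is the Lebesgue measure, and the last one is the equilibrium measure $\mu$. The set $J_1$ is the Julia set of $f$.

The Lyapunov exponents $\lambda_1\geq\cdots\geq\lambda_k$ of $\mu$ satisfy the inequality of Briend-Duval \cite{BD99}:
\begin{equation}\label{eq:BD}
\lambda_k\geq\tfrac12\Log d.
\end{equation}
The cases of equality are governed by absolute continuity. All the exponents are minimal if and only if $\mu\ll\sigma_0$, and this characterizes Latt\`es maps, see Ledrappier, Zdunik, Berteloot-Dupont and Dupont \cite{Led,Zdu,BeDu,Dup}. For $1\leq r\leq k-1$, Dujardin \cite{Duj12} showed that $\mu\ll\sigma_r$ forces the last $k-r$ exponents to be minimal, and Tapiero \cite{Tap} obtained the converse
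\begin{equation}\label{eq:Tap}
\lambda_r>\lambda_{r+1}=\cdots=\lambda_k=\tfrac12\Log d\ \Longrightarrow\ \mu\ll\sigma_r.
\end{equation}

\subsubsection{Dynamics on the intermediate Julia sets}

These results concern the smallest set of the filtration $J_1\supset\cdots\supset J_k$. On $J_q\setminus J_{q+1}$ the natural measure is $\sigma_q$. It is not invariant, so the theorems of Oseledec and Pesin do not apply. Dujardin proposed the following substitute.

\begin{conj}[Dujardin \cite{Duj12}]
Let $1\leq q\leq k-1$. For $\sigma_q$-almost every $x\in J_q\setminus J_{q+1}$, there is a subspace $\mathcal F_x\subset T_x\Pk$ of codimension $q$ such that
\begin{enumerate}
\item[(i)] $\limsup_n\frac1n\Log\|d_xf^n\cdot v\|\leq0$ for $v\in\mathcal F_x$,
\item[(ii)] $\limsup_n\frac1n\Log\|d_xf^n\cdot v\|\geq\frac12\Log d$ for $v\notin\mathcal F_x$.
\end{enumerate}
\end{conj}

He also suggested replacing the upper limit in (ii) by a lower limit. He proved that (i) holds on a subspace of dimension \emph{at least} $k-q$. He settled the case $q=1$ by means of the geometric intersection of currents, building on De Th\'elin's construction of saddle measures \cite{dT06}. Still for $q=1$, bounds on lower limits were obtained by De Th\'elin-Gauthier-Vigny \cite{dTGV} in the framework of families of maps. For $q\geq2$, Dujardin reduced the conjecture to a hypothesis $(H_q)$ on the local geometry of the iterates of $q$-planes, which he checked in the basins of algebraic attractors. To our knowledge the cases $2\leq q\leq k-1$ have remained open.

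The conjecture is motivated by situations where $T^q$ is laminated by stable manifolds, as in Bedford-Jonsson \cite{BJ} and Forn\ae ss-Sibony \cite{FS}. This cannot be the general explanation, since the Green current may fail to be laminar outside $J_2$ \cite{Duj16}.

\subsection{New results}

We denote by $s_{1,n}(x)\geq\cdots\geq s_{k,n}(x)$ the singular values of $d_xf^n$, and we set
$$a_{j,n}(x):=d^{-n}s_{j,n}(x)^2.$$
These are the eigenvalues of $\omega_n$ with respect to $\omega$. Positivity of forms and currents is always meant in the strong sense. Our first result is a finite time version of \eqref{eq:BD}, valid for every slice of $T^q$.

\begin{thm}\label{thm:expansion}
There are $C,\alpha>0$, depending only on $f$, with the following property. Let $1\leq q\leq k$ and let $S$ be a positive closed current of bidimension $(q,q)$ and of mass $1$. Then for all $n\geq0$ and $t>0$,
$$(T^q\wedge S)\big(\{a_{q,n}\leq t\}\big)\leq Ct^{\alpha}.$$
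In particular, for $(T^q\wedge S)$-almost every $x$, we have $s_{q,n}(x)\geq n^{-1/\alpha}d^{n/2}$ for all large $n$.
\end{thm}

No invariance is assumed. If $T^q\wedge S$ happens to be invariant, it follows that it has $q$ exponents at least equal to $\frac12\Log d$. This was known for $\mu$, for the saddle measures of \cite{dT06} on $\mathbb P^2$, and for the equilibrium measures of attracting sets \cite{Taf}.

The second result is a counterpart, for trace measures, of the Pesin formula of \cite[Theorem 1.2]{Tap}. The relative entropy $\Ent(\nu|\nu')$ of two probability measures is $\int\Log\frac{d\nu}{d\nu'}\,d\nu$ if $\nu\ll\nu'$, and $+\infty$ otherwise.

\begin{thm}\label{thm:pesin}
Let $0\leq r<q\leq k$ and
$$E_n:=2\int\Log(s_{r+1,n}\cdots s_{q,n})\,d\sigma_q-n(q-r)\Log d.$$
These integrals are finite, and there is $C>0$ depending only on $f$ such that
$$\sup_nE_n-C\ \leq\ \Ent(\sigma_q|\sigma_r)\ \leq\ \liminf_nE_n+C.$$
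\end{thm}

Following \cite{Duj12}, the current $T^q$ has at $\sigma_q$-almost every $x$ a tangent space $V_q(x)\subset T_x\Pk$, whose codimension is at most $q$ (see Section \ref{sec:tangent}). We set $V_k(x):=\{0\}$. Our third result proves the conjecture, with a lower limit in (ii).

\begin{thm}\label{thm:conj}
There is $\kappa>0$ such that, for every $1\leq q\leq k-1$ and for $\sigma_q$-almost every $x\in J_q\setminus J_{q+1}$:
\begin{enumerate}
\item $V_q(x)$ has codimension exactly $q$.
\item If $v\in V_q(x)$, then $\|d_xf^n\cdot v\|=o(n)$.
\item If $v\notin V_q(x)$, then $\|d_xf^n\cdot v\|\geq n^{-\kappa}d^{n/2}$ for all large $n$.
\end{enumerate}
\end{thm}

Item \textit{2.} is the part due to Dujardin. The rate $\frac12\Log d$ is optimal for every $q$, see Remark \ref{rmq:sharp}.

The measure $\sigma_q$ may also charge $J_{q+1}$, and the next theorem covers all cases at once. Let $\sigma:=\sigma_0+\cdots+\sigma_k$. For $I\subset\{0,\dots,k\}$, let $X_I$ be the set of points $x$ such that $\{q:\frac{d\sigma_q}{d\sigma}(x)>0\}=I$. Thus $\sigma_q$ is equivalent to $\sigma$ on $X_I$ if $q\in I$, and $\sigma_q(X_I)=0$ otherwise. A sequence of functions $u_n$ is \emph{bounded in measure} if the measure of $\{|u_n|\geq M\}$ tends to $0$ as $M\to\infty$, uniformly in $n$.

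\begin{thm}\label{thm:types}
Assume $\sigma(X_I)>0$. Then $I$ is an interval $\{r,r+1,\dots,p\}$, and the following holds for the restriction of $\sigma$ to $X_I$.
\begin{enumerate}
\item If $j\leq r$, then $a_{j,n}\to+\infty$ in measure.
\item If $r<j\leq p$, then $\Log a_{j,n}$ is bounded in measure, and $\frac1n\Log s_{j,n}\to\frac12\Log d$ almost everywhere.
\item If $j>p$, then $a_{j,n}\to0$ in measure.
\item Almost everywhere, $\codim V_r=r$, $\codim V_p=p$, $V_p\subset V_r$, and $V_q=V_r$ for $r\leq q<p$.
\end{enumerate}
\end{thm}

The flag $V_p\subset V_r$ thus plays the role of the Oseledec filtration around the exponent $\frac12\Log d$.

Finally, let $f$ be a surjective endomorphism of a compact K\"ahler manifold $(X,\omega)$ of dimension $k$, and let $d_j$ be the spectral radius of $f^*$ on $H^{j,j}(X)$. Assume $d_{q-1}<d_q$. If $\Omega$ is a smooth real closed $(q,q)$-form whose class satisfies $f^*\{\Omega\}=d_q\{\Omega\}$, then $d_q^{-n}(f^n)^*\Omega$ converges. When the limit is positive and nonzero, we call it a \emph{Green current of order $q$}. We refer to Dinh-Sibony \cite{DS05,DS10} for these currents, and to \cite{BBR} for recent work.

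\begin{thm}\label{thm:kahler}
Let $1\leq q\leq k-1$ with $d_{q-1}<d_q$, and let $T_q$ be a Green current of order $q$, with tangent spaces $V(x)$. There is $\kappa>0$ such that, for $(T_q\wedge\omega^{k-q})$-almost every $x$ and all large $n$,
$$s_{q,n}(x)\geq n^{-\kappa}\Big(\frac{d_q}{d_{q-1}}\Big)^{n/2},\qquad \|d_xf^n|_{V(x)}\|\leq n^{\kappa}\Big(\frac{d_{q+1}}{d_q}\Big)^{n/2}.$$
If moreover $d_q^2>d_{q-1}d_{q+1}$, then $\codim V(x)=q$, and every $v\notin V(x)$ has lower Lyapunov exponent at least $\frac12\Log(d_q/d_{q-1})$.
\end{thm}

When $d_q$ is larger than all the other degrees, these are the bounds proved by De Th\'elin \cite{dT08} for invariant measures of entropy $\Log d_q$.

\subsection{Outlines of the proofs}

\subsubsection{Reference measures and upper bounds}

Theorem \ref{thm:pesin} uses an idea of \cite{Tap}. There, $\mu=T^k$ is compared with the measures
$$T^r\wedge dd^c|W^{r+1}|^2\wedge\cdots\wedge dd^c|W^k|^2,$$
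in which $k-r$ factors $T$ are replaced by flat forms in coordinates $W^j$ adapted to the dynamics. Such a measure is absolutely continuous with respect to $\sigma_r$, and the exponents can be read from its Jacobian. Its gap with $\mu$ is measured by Jensen's inequality, following Ledrappier \cite{Led}.

The $W^j$ are normal forms attached to $\mu$-generic backward orbits, and they are not available here. The functions $d^{-n/2}f^n$, read in a chart, play a similar role. The associated flat form is comparable to $\omega_n$, and our reference measures are
\begin{equation}\label{eq:reference}
T^r\wedge\omega_n^{q-r}\wedge\omega^{k-q}.
\end{equation}
They have mass $1$ and converge to $\sigma_q$. Their density with respect to $\sigma_r$ is at least $2^{-k}a_{r+1,n}\cdots a_{q,n}$. This gives all our upper bounds on the singular values. For $q=r+1$ it is the argument of \cite{Duj12}.

\subsubsection{Lower bounds}

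For the smooth measure $\omega_n^q\wedge\omega^{k-q}$, the analogue of Theorem \ref{thm:expansion} is immediate: we have $\omega_n^q\leq qt\,\omega_n^{q-1}\wedge\omega$ on $\{a_{q,n}\leq t\}$, and the right-hand side has mass $qt$. This is an infinitesimal form of the area count of Briend-Duval \cite{BD01}. Filip-Tosatti \cite{FT} use a cohomological computation of the same kind on K3 surfaces. The problem is to pass to $\sigma_q$, and there are two difficulties.

\medskip
\textbullet\ The set $\{a_{q,n}\leq t\}$ moves with $n$, so weak convergence is of no use, and there is no invariance to exploit. We replace its indicator function by a bounded difference $\chi$ of two quasi-plurisubharmonic functions built from $\Lambda^{q-1}df^n$ and $\Lambda^qdf^n$. We then integrate by parts, as Dinh-Sibony do with d.s.h.\ functions \cite{DSsurvey}. The mass of $dd^c\chi$ is $O(d^n)$, while the potentials of $T$ and $\omega_n$ differ by $O(d^{-n})$.

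\medskip
\textbullet\ The resulting error is bounded, but not small. We therefore compare $T$ with $\omega_{n+m}$ instead of $\omega_n$. The error becomes $O(d^{-m})$, and the main term is multiplied by a factor $A^m$ independent of $n$.

\medskip
The outcome is a single inequality, Theorem \ref{thm:comparison}. For small $t$ it gives Theorem \ref{thm:expansion}. For large $t$ it shows that minimal growth implies absolute continuity. We neither use nor prove the hypothesis $(H_q)$.

\section{Pluripotential aspects}

\subsection{Comparison of $T^q$ with $\omega_n^{q-1}\wedge\omega$}

We use the Bedford-Taylor product of positive closed currents with currents having continuous potentials. It is continuous under uniform convergence of the potentials, see \cite{BT} and \cite[Chapter III]{Dem}. Since $(f^n)^*T=d^nT$, we have
\begin{equation}\label{eq:potential}
T=\omega_n+d^{-n}dd^c(g\circ f^n).
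\end{equation}
In particular, the currents $T^i\wedge\omega_n^j$ have mass $1$ and converge to $T^{i+j}$.

For a smooth function $\phi$, let $M_\phi$ be the smallest number such that $\pm dd^c\phi\leq M_\phi\,\omega$ and $d\phi\wedge d^c\phi\leq M_\phi\,\omega$. This section is devoted to the following inequality.

\begin{thm}\label{thm:comparison}
There are $A\geq1$ and $C>0$, depending only on $f$, with the following property. Let $1\leq q\leq k$, let $S$ be a positive closed current of bidimension $(q,q)$ and of mass $1$, and let $\phi:\Pk\to[0,1]$ be smooth. Then for all $n,m\geq0$ and $t>0$,
$$\int_{\{a_{q,n}\leq t\}}\phi\ T^q\wedge S\ \leq\ CA^mt\int\phi\ \omega_n^{q-1}\wedge\omega\wedge S\ +\ Cd^{-m}\big(1+M_\phi d^{-n}\big).$$
\end{thm}

The proof has three steps. The first two take place on an arbitrary compact K\"ahler manifold $(X,\omega)$ of dimension $k$.

\subsection{Step 1 : Singular values and quasi-plurisubharmonic functions}

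Let $h:X\to X$ be a surjective holomorphic map. Let $b_1\geq\cdots\geq b_k\geq0$ be the eigenvalues of $h^*\omega$ with respect to $\omega$, and let $e_j$ be their $j$-th elementary symmetric function, with $e_0=1$. The functions $e_j$ are smooth, and
\begin{equation}\label{eq:ej}
b_1\cdots b_j\leq e_j\leq2^k\,b_1\cdots b_j.
\end{equation}
If $\theta$ is a smooth closed $(1,1)$-form, a quasi-plurisubharmonic function $u$ is called $\theta$-psh when $\theta+dd^cu\geq0$.

\begin{lemma}\label{lem:psh}
There is $C_1>0$, depending only on $(X,\omega)$, such that the following holds with $\theta:=C_1(\omega+h^*\omega)$. If $c_0>0$ and $c_1,\dots,c_k\geq0$, then $\Log(\sum_jc_je_j)$ is smooth and $\theta$-psh.
\end{lemma}

\pf The function $e_j$ is the squared norm of the holomorphic section $\Lambda^jdh$ of the Hermitian bundle $\Lambda^jT^*X\otimes h^*\Lambda^jTX$. The curvature of this bundle, evaluated on $(\xi,\bar\xi)$, is a Hermitian endomorphism of norm at most a constant times $\|\xi\|^2+\|dh\cdot\xi\|^2$. The constant depends only on the curvature of $X$. Now a holomorphic section $s$ of a Hermitian bundle with curvature $\mathcal R$ satisfies
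$$i\partial\bar\partial\Log\|s\|^2\geq-\langle i\mathcal Rs,s\rangle/\|s\|^2$$
outside its zero set. So, for a suitable $C_1$, the function $\Log e_j$ is $\theta$-psh outside a proper analytic set. Being bounded above, it is $\theta$-psh on $X$. Constants are $\theta$-psh since $\theta\geq0$. Finally, $\Log(e^u+e^v)$ is $\theta$-psh whenever $u$ and $v$ are.\qed

\subsection{Step 2 : Construction of the test functions}

\begin{lemma}\label{lem:test}
Let $1\leq q\leq k$ and $\tau,\eta>0$. There are a smooth function $\chi:X\to[0,1]$ and a smooth closed form $\Theta$, cohomologous to $2\theta$, such that:
\begin{enumerate}
\item $\pm dd^c\chi\leq\Theta$.
\item $\chi\geq\frac13$ on $\{b_q\leq\tau\}$.
\item $\chi\,h^*\omega^q\leq k4^k\tau\ h^*\omega^{q-1}\wedge\omega+\eta\,\omega^q$.
\end{enumerate}
\end{lemma}

\pf Let us define
$$P:=2^k\tau\,e_{q-1}+\eta,\qquad u_1:=\Log(P+e_q),\qquad u_2:=\Log(2P+e_q),$$
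$$\chi:=u_2-u_1=\Log\Big(1+\frac{P}{P+e_q}\Big),\qquad\Theta:=2\theta+dd^c(u_1+u_2).$$
We have $0\leq\chi\leq\Log2$. The forms $\Theta+dd^c\chi=2(\theta+dd^cu_2)$ and $\Theta-dd^c\chi=2(\theta+dd^cu_1)$ are positive by Lemma \ref{lem:psh}, which gives Item \textit{1}. If $b_q\leq\tau$, then $e_q\leq P$ by \eqref{eq:ej}. Hence $\chi\geq\Log\frac32\geq\frac13$, which gives Item \textit{2}.

Item \textit{3.} is pointwise. It is clear where $b_q=0$, since $h^*\omega^q$ vanishes there. At any other point, \eqref{eq:ej} gives
\begin{equation}\label{eq:chi}
\chi\leq\frac{P}{e_q}\leq\frac{4^k\tau}{b_q}+\frac{\eta}{e_q}.
\end{equation}
Write $\omega=\sum\beta_j$ and $h^*\omega=\sum b_j\beta_j$ at this point, with $\beta_j$ positive of rank one. For $K\subset\{1,\dots,k\}$, let $b_K$ and $\beta_K$ be the products of the $b_j$ and of the $\beta_j$ over $j\in K$. Summing over $|K|=q$, we have $\omega^q=q!\sum\beta_K$ and
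$$h^*\omega^q=q!\sum_Kb_K\beta_K,\qquad h^*\omega^{q-1}\wedge\omega=(q-1)!\sum_K\Big(\sum_{j\in K}b_{K\setminus\{j\}}\Big)\beta_K.$$
The largest element $j$ of $K$ is at least $q$, so $b_K\leq b_q\,b_{K\setminus\{j\}}$. We also have $b_K\leq e_q$. Therefore
$$h^*\omega^q\leq q\,b_q\ h^*\omega^{q-1}\wedge\omega\qquad\text{and}\qquad h^*\omega^q\leq e_q\,\omega^q.$$
Together with \eqref{eq:chi}, this gives Item \textit{3}.\qed

\begin{lemma}\label{lem:local}
Let $\phi:X\to[0,1]$ be smooth. Then
$$\pm dd^c(\phi\chi)\leq\Theta':=2\Theta+\tfrac12dd^c(\chi^2)+2M_\phi\,\omega.$$
\end{lemma}

\pf We expand
$$dd^c(\phi\chi)=\phi\,dd^c\chi+\chi\,dd^c\phi+(d\phi\wedge d^c\chi+d\chi\wedge d^c\phi).$$
With either sign, the first two terms are at most $\Theta$ and $M_\phi\omega$. By Cauchy-Schwarz inequality, the third one is at most $d\phi\wedge d^c\phi+d\chi\wedge d^c\chi$. It remains to note that
$$d\chi\wedge d^c\chi=\tfrac12dd^c(\chi^2)-\chi\,dd^c\chi\leq\tfrac12dd^c(\chi^2)+\Theta,$$
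and that $d\phi\wedge d^c\phi\leq M_\phi\omega$.\qed

\subsection{Step 3 : Integration by parts}

We return to $\Pk$. The mass $\|\Xi\|:=\int\Xi\wedge\omega^{k-1}$ of a positive closed $(1,1)$-form $\Xi$ depends only on its cohomology class.

\begin{lemma}\label{lem:parts}
Let $S$ be as in Theorem \ref{thm:comparison}. Let $\psi$ be a smooth function and $\Xi$ a smooth closed form such that $\pm dd^c\psi\leq\Xi$. Then for every $N\geq0$,
$$\Big|\int\psi\ T^q\wedge S-\int\psi\ \omega_N^q\wedge S\Big|\leq q\,\|g\|_\infty\,d^{-N}\|\Xi\|.$$
\end{lemma}

\pf The current $R:=\sum_{i=0}^{q-1}T^i\wedge\omega_N^{q-1-i}\wedge S$ is positive and closed, of bidimension $(1,1)$ and of mass $q$. By \eqref{eq:potential},
$$T^q\wedge S-\omega_N^q\wedge S=(T-\omega_N)\wedge R=d^{-N}dd^c\big((g\circ f^N)R\big).$$
The difference to be estimated is thus $d^{-N}\int(g\circ f^N)\,dd^c\psi\wedge R$. The total variation of the measure $dd^c\psi\wedge R$ is at most $\int\Xi\wedge R=q\|\Xi\|$.\qed

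\medskip
\pf[Proof of Theorem \ref{thm:comparison}] We apply Lemma \ref{lem:test} with $h=f^n$ and $\tau=td^n$. Since $b_j=d^na_{j,n}$, we get $\chi\geq\frac13$ on $\{a_{q,n}\leq t\}$ and
\begin{equation}\label{eq:smoothbound}
\chi\,\omega_n^q\leq k4^kt\ \omega_n^{q-1}\wedge\omega+\eta\,\omega^q.
\end{equation}
The form $\Theta'$ of Lemma \ref{lem:local} has mass $4C_1(1+d^n)+2M_\phi$, which depends neither on $t$ nor on $\eta$. Lemma \ref{lem:parts} with $\psi=\phi\chi$ and $N=n+m$ then gives
$$\frac13\int_{\{a_{q,n}\leq t\}}\phi\ T^q\wedge S\leq\int\phi\chi\ \omega_{n+m}^q\wedge S+Cd^{-m}(1+M_\phi d^{-n}).$$
Choose $B\geq1$ such that $\omega_1\leq B\omega$, and set $A:=B^k$. Pulling back by the iterates of $f$, we get $\omega_{n+m}\leq B^m\omega_n$, hence $\omega_{n+m}^q\leq A^m\omega_n^q$. By \eqref{eq:smoothbound}, the integral on the right-hand side is at most
$$A^m\Big(k4^kt\int\phi\ \omega_n^{q-1}\wedge\omega\wedge S+\eta\Big).$$
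We conclude by letting $\eta$ tend to $0$.\qed

\section{Tangential aspects}\label{sec:tangent}

The method of this section is that of \cite{Duj12}. We give the proofs, in the form needed later.

\subsection{Tangent spaces of a positive current}

Let $\mathcal T$ be a positive current of bidimension $(l,l)$ on a compact K\"ahler manifold $(X,\omega)$, with $l\geq1$, and let $\sigma_{\mathcal T}:=\mathcal T\wedge\omega^l$. The Radon-Nikodym derivative of $\mathcal T$ with respect to $\sigma_{\mathcal T}$ is a field of strongly positive $(l,l)$-vectors. So at $\sigma_{\mathcal T}$-almost every $x$ there are finitely many $l$-planes $\Pi_i\subset T_xX$, and weights $c_i>0$ of sum $1$, such that for every continuous $(l,l)$-form $\Phi$
\begin{equation}\label{eq:polar}
\frac{d(\mathcal T\wedge\Phi)}{d\sigma_{\mathcal T}}(x)=\sum_ic_i\,\frac{\Phi|_{\Pi_i}}{\omega^l|_{\Pi_i}}.
\end{equation}
The \emph{tangent space} of $\mathcal T$ at $x$ is $V(x):=\sum_i\Pi_i$. Its dimension is at least $l$. If it equals $l$, then all the $\Pi_i$ coincide with $V(x)$.

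We identify real $(1,1)$-forms with Hermitian endomorphisms by means of $\omega$. For $\Phi=\beta\wedge\omega^{l-1}$, the right-hand side of \eqref{eq:polar} is $\tr(H(x)\beta)$, where $H(x):=\frac1l\sum c_i\,\mathrm{pr}_{\Pi_i}$ and $\mathrm{pr}$ denotes the orthogonal projection. The endomorphism $H(x)$ is determined by $\mathcal T$ and is measurable in $x$. Its range is $V(x)$, which therefore does not depend on the choice of the $\Pi_i$. Let $c(x)$ be the smallest nonzero eigenvalue of $H(x)$. Taking $\beta=(f^n)^*\omega$, we obtain
\begin{equation}\label{eq:tangential}
\mathcal T\wedge(f^n)^*\omega\wedge\omega^{l-1}\ \geq\ c(x)\,\|d_xf^n|_{V(x)}\|^2\ \sigma_{\mathcal T}.
\end{equation}

We will also use Cauchy's interlacing inequalities: if $V\subset T_xX$ has codimension $j$, then
\begin{equation}\label{eq:interlace}
\text{the $i$-th singular value of }d_xf^n|_V\text{ is at least }s_{i+j,n}(x).
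\end{equation}

\begin{lemma}\label{lem:linear}
Let $V\subset T_xX$ have codimension at most $q$. Assume that $s_{q,n}(x)>0$ for large $n$ and that $\|d_xf^n|_V\|=o(s_{q,n}(x))$. Then $\codim V=q$, and for every $v\notin V$ we have $\liminf_n\|d_xf^n\cdot v\|/s_{q,n}(x)>0$.
\end{lemma}

\pf By \eqref{eq:interlace}, the norm of $d_xf^n$ on any subspace of codimension less than $q$ is at least $s_{q,n}(x)$. This shows that $\codim V=q$. Applied to $V\oplus\mathbb Cv$, it gives
$s_{q,n}(x)\leq C_v\big(\|d_xf^n|_V\|+\|d_xf^n\cdot v\|\big)$, with $C_v$ independent of $n$.\qed

\subsection{Growth along the tangent spaces of $T^q$}

For $0\leq q\leq k-1$, let $V_q(x)$ be the tangent space of $T^q$ and let
$$\tau_{q,n}(x):=d^{-n}\|d_xf^n|_{V_q(x)}\|^2.$$
Since $\codim V_q\leq q$, \eqref{eq:interlace} gives
\begin{equation}\label{eq:atau}
a_{q+1,n}\leq\tau_{q,n}\qquad\sigma_q\text{-almost everywhere}.
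\end{equation}

\begin{prop}\label{prop:tangent}
Let $0\leq q\leq k-1$. With respect to the measure $\sigma_q$:
\begin{enumerate}
\item $\tau_{q,n}$ is bounded in measure, and $\tau_{q,n}=o(n^2)$ almost everywhere.
\item If $E$ is a Borel set such that $\sigma_{q+1}(E)=0$, then $\tau_{q,n}\to0$ in measure on $E$.
\item $d^n\tau_{q,n}=o(n^2)$ almost everywhere outside $J_{q+1}$.
\end{enumerate}
\end{prop}

\pf Write $T^q\wedge\omega_n\wedge\omega^{k-q-1}=\rho_n\sigma_q$. By \eqref{eq:tangential}, we have $\tau_{q,n}\leq\rho_n/c$, where the function $c$ is positive and independent of $n$. So it suffices to prove the three items for $\rho_n$.

\smallskip
\noindent\textit{1.} We have $\int\rho_n\,d\sigma_q=1$. Hence $\rho_n$ is bounded in measure, and $\sum n^{-2}\rho_n$ converges almost everywhere.

\smallskip
\noindent\textit{2.} The measures $\rho_n\sigma_q$ converge weakly to $\sigma_{q+1}$. For every compact set $K\subset E$, we get $\limsup_n\int_K\rho_n\,d\sigma_q\leq\sigma_{q+1}(K)=0$. We conclude by inner regularity of $\sigma_q$.

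\smallskip
\noindent\textit{3.} Let $\phi\geq0$ be smooth, with support disjoint from $J_{q+1}$. By \eqref{eq:potential},
$$d^n\int\phi\rho_n\,d\sigma_q=-\int(g\circ f^n)\,dd^c\phi\wedge T^q\wedge\omega^{k-q-1}\leq\|g\|_\infty M_\phi.$$
So $\sum n^{-2}d^n\rho_n$ converges almost everywhere on $\{\phi>0\}$. Countably many such sets cover the complement of $J_{q+1}$.\qed

\section{Proofs of Theorems \ref{thm:expansion} to \ref{thm:types}}

\subsection{Proof of Theorem \ref{thm:expansion} and proof of Theorem \ref{thm:conj}}

We may assume $t\leq1$. Theorem \ref{thm:comparison} with $\phi=1$ gives, for every $m\geq0$,
$$(T^q\wedge S)\big(\{a_{q,n}\leq t\}\big)\leq C(A^mt+d^{-m}).$$
Let $m$ be the largest integer such that $(Ad)^m\leq1/t$, and set $\alpha:=\Log d/\Log(Ad)$. Then $A^mt\leq d^{-m}\leq d\,t^\alpha$, which proves the estimate. For $t=n^{-2/\alpha}$ the bound is summable in $n$. By Borel-Cantelli lemma, at almost every point we have $a_{q,n}>n^{-2/\alpha}$ for large $n$. This proves Theorem \ref{thm:expansion}.

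\medskip
Now take $S=\omega^{k-q}$. For $\sigma_q$-almost every $x\notin J_{q+1}$, Theorem \ref{thm:expansion} and Item \textit{3.} of Proposition \ref{prop:tangent} give
$$s_{q,n}(x)\geq n^{-1/\alpha}d^{n/2}\ \text{ for large }n,\qquad\|d_xf^n|_{V_q(x)}\|=o(n).$$
Lemma \ref{lem:linear} applies to $V_q(x)$, and Theorem \ref{thm:conj} follows with $\kappa:=1+1/\alpha$.\qed

\subsection{Proof of Theorem \ref{thm:pesin}}

Let $D_n:=a_{r+1,n}\cdots a_{q,n}$, so that $E_n=\int\Log D_n\,d\sigma_q$. We use the functions $e_j$ and the form $\theta$ of Lemma \ref{lem:psh} for $h=f^n$. Below, $O(1)$ stands for a quantity bounded by a constant depending only on $f$.

We begin with the second inequality. Consider the smooth probability measures
$$\sigma_{j,n}:=\omega_n^j\wedge\omega^{k-j}=\tbinom kj^{-1}d^{-jn}e_j\ \omega^k.$$
For $\eta>0$, the function $u:=\Log(e_j+\eta)$ is $\theta$-psh, so $\pm dd^cu\leq2\theta+dd^cu$. The last form has mass $2C_1(1+d^n)$. Lemma \ref{lem:parts} with $N=n$ gives $\int u\,d\sigma_q=\int u\,d\sigma_{q,n}+O(1)$, uniformly in $\eta$. Since $\Log e_j$ is Lebesgue integrable, monotone convergence shows that $\Log e_j\in L^1(\sigma_q)$ and that
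\begin{equation}\label{eq:logej}
\int\Log e_j\,d\sigma_q=\int\Log e_j\,d\sigma_{q,n}+O(1).
\end{equation}
On $\{e_q>0\}$, which has full measure for $\sigma_q$ and for $\sigma_{q,n}$, \eqref{eq:ej} gives
$$\Log D_n=\Log\frac{d^{-qn}e_q}{d^{-rn}e_r}+O(1)=\Log\frac{d\sigma_{q,n}}{d\sigma_{r,n}}+O(1).$$
By \eqref{eq:logej} for $j=q$ and $j=r$, $E_n$ is finite and $E_n=\Ent(\sigma_{q,n}|\sigma_{r,n})+O(1)$. The relative entropy is jointly lower semicontinuous for the weak topology, because
$$\Ent(\nu|\nu')=\sup_{\psi\in C^0}\Big(\int\psi\,d\nu-\Log\int e^\psi\,d\nu'\Big),$$
see \cite[Section 6.2]{DZ}. Since $\sigma_{j,n}\to\sigma_j$, we obtain $\Ent(\sigma_q|\sigma_r)\leq\liminf_nE_n+C$.

\medskip
For the first inequality we use the reference measure \eqref{eq:reference}. On a plane $\Pi$ of codimension $r$, the ratio of $\omega_n^{q-r}\wedge\omega^{k-q}$ to $\omega^{k-r}$ is the mean of the products of $q-r$ eigenvalues of $\omega_n|_\Pi$. By \eqref{eq:interlace}, it is at least $2^{-k}D_n$. So \eqref{eq:polar} gives
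$$\int D_n\,d\sigma_r\leq2^k\int T^r\wedge\omega_n^{q-r}\wedge\omega^{k-q}=2^k.$$
We may assume that $\Ent(\sigma_q|\sigma_r)$ is finite, and write $\sigma_q=\psi\sigma_r$. By Jensen's inequality,
$$E_n-\Ent(\sigma_q|\sigma_r)=\int\Log\frac{D_n}{\psi}\,d\sigma_q\leq\Log\int D_n\,d\sigma_r\leq k\Log2.$$
This completes the proof.\qed

\begin{rmq}
For $q=k$ this gives another proof of Tapiero's implication \eqref{eq:Tap}. Indeed $s_{r+1,n}\cdots s_{k,n}=\|\Lambda^{k-r}(d_xf^n)^{-1}\|^{-1}$ and $\mu$ is invariant, so $E_n$ is superadditive. If the last $k-r$ exponents are minimal, then $E_n/n\to0$. Hence $E_n\leq0$ for all $n$, and $\Ent(\mu|\sigma_r)$ is finite.
\end{rmq}

\subsection{Proof of Theorem \ref{thm:types}}

We first apply Theorem \ref{thm:comparison} with large values of $t$.

\begin{prop}\label{prop:singular}
Let $1\leq q\leq k$, and let $E$ be a Borel set such that $\sigma_{q-1}(E)=0$. Then $a_{q,n}\to+\infty$ in $\sigma_q$-measure on $E$.
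\end{prop}

\pf Fix $t>0$ and a compact set $K\subset E$. Let $\phi:\Pk\to[0,1]$ be smooth and equal to $1$ on $K$. Since $\omega_n^{q-1}\wedge\omega^{k-q+1}\to\sigma_{q-1}$, Theorem \ref{thm:comparison} with $S=\omega^{k-q}$ gives, for every $m$,
$$\limsup_n\ \sigma_q\big(K\cap\{a_{q,n}\leq t\}\big)\leq CA^mt\int\phi\,d\sigma_{q-1}+Cd^{-m}.$$
The infimum over $\phi$ of the last integral is $\sigma_{q-1}(K)=0$. Letting then $m$ tend to infinity, we see that the left-hand side is zero. We conclude by inner regularity.\qed

\medskip
Assume now $\sigma(X_I)>0$, and set $r:=\min I$ and $p:=\max I$. All statements below refer to $\sigma|_{X_I}$. This finite measure is absolutely continuous with respect to $\sigma_q$ for each $q\in I$. So it inherits from $\sigma_q$ the properties that hold almost everywhere or in measure. We therefore have:
\begin{enumerate}
\item[(a)] If $p\geq1$, then $1/a_{p,n}$ is bounded in measure, and almost everywhere it is at most $n^{2/\alpha}$ for large $n$ (Theorem \ref{thm:expansion}).
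\item[(b)] If $q\in I$ and $q<k$, then $\tau_{q,n}$ is bounded in measure and is $o(n^2)$ almost everywhere (Proposition \ref{prop:tangent}).
\item[(c)] If $q\in I$, $q<k$ and $q+1\notin I$, then $\tau_{q,n}\to0$ in measure (Proposition \ref{prop:tangent}).
\item[(d)] If $r\geq1$, then $a_{r,n}\to+\infty$ in measure (Proposition \ref{prop:singular}).
\end{enumerate}

Suppose that some $q<p$ satisfies $q\in I$ and $q+1\notin I$. Then $a_{p,n}\leq a_{q+1,n}\leq\tau_{q,n}\to0$ by \eqref{eq:atau} and (c), which contradicts (a). So $I$ is an interval.

Item \textit{1.} follows from (d). Item \textit{2.} follows from (a), (b) and the inequalities $a_{p,n}\leq a_{j,n}\leq\tau_{r,n}$ for $r<j\leq p$. Item \textit{3.} follows from \eqref{eq:atau} and from (c) with $q=p$.

\medskip
Let us prove Item \textit{4}. For $q\in I$, the norm of $d^{-n/2}df^n$ on $V_r+V_q$ is bounded in measure by (b). By (d) and \eqref{eq:interlace}, this space has codimension at least $r$ almost everywhere. Since $\codim V_r\leq r$, we get $\codim V_r=r$ and $V_q\subset V_r$. In the same way, (a), (c) and \eqref{eq:interlace} give $\codim V_p=p$ when $0<p<k$. The cases $p=0$ and $p=k$ are trivial.

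It remains to prove $V_r\subset V_q$ for $r<q<p$. Let $\xi$ be a continuous $(1,0)$-form on $\Pk$ and set
$$\Phi_n:=\omega_n^{q-r}\wedge i\xi\wedge\bar\xi\wedge\omega^{k-q-1}.$$
At a point of $X_I$, choose an orthonormal basis of $V_r$ that diagonalizes $\omega_n|_{V_r}$. Let $\xi_j$ be the coordinates of $\xi|_{V_r}$ in this basis. Up to a positive constant, the ratio of $\Phi_n$ to $\omega^{k-r}$ on $V_r$ is $\sum_j|\xi_j|^2\pi_j$. Here $\pi_j$ is the elementary symmetric function of degree $q-r$ of the eigenvalues other than the $j$-th one. By \eqref{eq:interlace}, the $q-r+1$ largest eigenvalues are at least $a_{q+1,n}\geq a_{p,n}$. So every $\pi_j$ is at least $w_n:=\min(1,a_{p,n})^{q-r}$.

Since $\dim V_r=k-r$ on $X_I$, all the planes in formula \eqref{eq:polar} for $T^r$ are equal to $V_r$ there. Hence, for a constant $c'>0$,
$$T^r\wedge\Phi_n\ \geq\ c'\,\mathbf 1_{X_I}\,w_n\,\|\xi|_{V_r}\|^2\ \sigma_r.$$
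Let $w$ be a weak-$*$ cluster value of $(w_n)$ in $L^\infty(\sigma_r|_{X_I})$. It is positive almost everywhere: on $\{w=0\}$ a subsequence of $a_{p,n}$ tends to $0$ in measure, so this set is negligible by (a). Passing to the limit, we get
$$T^q\wedge i\xi\wedge\bar\xi\wedge\omega^{k-q-1}\ \geq\ c'\,\mathbf 1_{X_I}\,w\,\|\xi|_{V_r}\|^2\ \sigma_r.$$
Let us take densities with respect to $\sigma$, and let $\xi$ run through a countable dense family. For almost every $x\in X_I$, the inequality between the densities then holds for every covector $\xi$ at $x$. By \eqref{eq:polar}, the density on the left is zero when $\xi$ vanishes on $V_q(x)$. Such a covector must therefore vanish on $V_r(x)$, that is, $V_r(x)\subset V_q(x)$.\qed

\begin{rmq}\label{rmq:sharp}\
\begin{enumerate}
\item Let $[P_0:\cdots:P_q]$ be a Latt\`es map of $\mathbb P^q$ of degree $d$, with $q<k$, and let $f:=[P_0:\cdots:P_q:z_{q+1}^d:\cdots:z_k^d]$. Near $\{z_{q+1}=\cdots=z_k=0\}$, the current $T$ is the pull-back of the Green current of the Latt\`es map by the linear projection. So $T^{q+1}=0$ there, and $\sigma_q$ is nonzero and absolutely continuous. By Theorem \ref{thm:types}, at $\sigma_q$-almost every point of this neighborhood the $q$ largest exponents equal $\frac12\Log d$. The rate in Theorem \ref{thm:conj} is thus optimal.
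\item In Item 2.\ of Theorem \ref{thm:types}, boundedness in measure cannot be replaced by boundedness almost everywhere. For a Latt\`es map of $\mathbb P^1$ we have $a_{1,n}=\psi/\psi\circ f^n$, where the density $\psi$ of $\mu$ is unbounded. By ergodicity, $\liminf_na_{1,n}=0$ almost everywhere.
\end{enumerate}
\end{rmq}

\section{Proof of Theorem \ref{thm:kahler}}

The current $T_q$ need not be a power of a $(1,1)$-current, so Lemma \ref{lem:parts} has to be replaced. There is an integer $\ell$ such that the norm of $(f^n)^*$ on $H^{j,j}(X)$ is at most $Cn^\ell d_j^n$, for all $j$ and all $n\geq1$. Here and below, $C$ depends only on $(X,\omega)$, $f$ and $\Omega$.

By the $dd^c$-lemma, $d_q^{-1}f^*\Omega-\Omega=dd^cU$ for a smooth real $(q-1,q-1)$-form $U$. We have $\pm U\leq C\omega^{q-1}$ and $\Omega\leq C\omega^q$. Setting $\Omega_N:=d_q^{-N}(f^N)^*\Omega$, we get
\begin{equation}\label{eq:series}
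T_q-\Omega_N=dd^c\sum_{j\geq N}d_q^{-j}(f^j)^*U.
\end{equation}
The series converges in $L^1$ because $d_{q-1}<d_q$.

Let $n,m\geq1$ and $\tau,\eta>0$, and let $\chi,\Theta$ be given by Lemma \ref{lem:test} for $h=f^n$. If $\pm\gamma\leq\gamma'$ and $\pm\beta\leq\beta'$, then $\pm\gamma\wedge\beta\leq\gamma'\wedge\beta'$. Since $\Theta$ is cohomologous to $2C_1(\omega+(f^n)^*\omega)$, we obtain for $i\geq1$
\begin{align*}
\Big|\int(f^{n+i})^*U\wedge dd^c\chi\wedge\omega^{k-q}\Big|
&\leq C\int(f^{n+i})^*\omega^{q-1}\wedge\big(\omega+(f^n)^*\omega\big)\wedge\omega^{k-q}\\
&\leq C\,n^\ell d_q^n\ i^\ell d_{q-1}^i.
\end{align*}
For the last line we have written $(f^{n+i})^*\omega^{q-1}\wedge(f^n)^*\omega=(f^n)^*\big((f^i)^*\omega^{q-1}\wedge\omega\big)$. Fix $\delta$ such that $d_{q-1}/d_q<\delta<1$. Summing over $i\geq m$ in \eqref{eq:series}, we get
$$\int\chi\ T_q\wedge\omega^{k-q}\leq\int\chi\ \Omega_{n+m}\wedge\omega^{k-q}+Cn^\ell\delta^m.$$
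As in Step 3, there is $A\geq1$ such that $\Omega_{n+m}\leq CA^md_q^{-n}(f^n)^*\omega^q$. We apply Items \textit{2.} and \textit{3.} of Lemma \ref{lem:test}, and we let $\eta$ tend to $0$. This gives
$$(T_q\wedge\omega^{k-q})\big(\{s_{q,n}^2\leq\tau\}\big)\leq Cn^\ell\Big(A^m\tau\Big(\frac{d_{q-1}}{d_q}\Big)^n+\delta^m\Big).$$
Let $m$ be the smallest positive integer such that $\delta^m\leq n^{-\ell-2}$. Then $A^m$ grows at most polynomially with $n$. For $\tau=n^{-2\kappa}(d_q/d_{q-1})^n$ with $\kappa$ large, the right-hand side is $O(n^{-2})$. Borel-Cantelli lemma gives the first inequality of the theorem.

For the second one, note that $T_q$ is cohomologous to $\Omega_n$. Hence
$$\int T_q\wedge(f^n)^*\omega\wedge\omega^{k-q-1}=d_q^{-n}\int(f^n)^*(\Omega\wedge\omega)\wedge\omega^{k-q-1}\leq Cn^\ell\Big(\frac{d_{q+1}}{d_q}\Big)^n.$$
By \eqref{eq:tangential}, the series $\sum_nn^{-\ell-2}(d_q/d_{q+1})^n\|d_xf^n|_{V(x)}\|^2$ converges almost everywhere. This gives the second inequality, after increasing $\kappa$.

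Finally, if $d_q^2>d_{q-1}d_{q+1}$, the two inequalities show that $\|d_xf^n|_{V(x)}\|=o(s_{q,n}(x))$. The last assertion then follows from Lemma \ref{lem:linear}.\qed

\end{document}
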